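\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\def\la{\lambda}
\def\La{\Lambda}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\si{\sigma}
\def\om{\omega}
\def\re{{\mathbb R}}
\def\na{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\M{{\mathbb M}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}

\title{A single external field makes ground states periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

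\begin{document}

\begin{abstract}
We prove that for an expanding map there is a Lipschitz function $g$ such that, for every Lipschitz function $F$, the maximizing measure of $F+tg$ is unique, periodic and stable for all $t$ outside a closed set of Hausdorff dimension zero. Such functions $g$ are generic and prevalent, and on a manifold they can be taken $C^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(X,d)$ is a compact metric space and $T:X\to X$ is \emph{expanding}. That is, $T$ is Lipschitz and there is $0<\la<1$ with the following property: every point has a neighborhood $U$ such that $T^{-1}U$ is the disjoint union of the images of finitely many inverse branches $U\to X$ (at least one), each of which is a $\la$-contraction. The space $\Lip(X)$ of real Lipschitz functions carries the norm $\|F\|=\sup|F|+\Lip(F)$.

For a continuous $F$, let $\beta(F)$ be the largest integral of $F$ with respect to a $T$-invariant probability. The measures attaining it are called \emph{maximizing}. The \emph{ground states} of $F$ are the accumulation points of the equilibrium states of $sF$ as $s\to+\infty$, and they are always maximizing. Let $\cO$ be the set of $F\in\Lip(X)$ for which there is a periodic orbit whose measure is the only maximizing measure of every function in a neighborhood of $F$. This set is open by definition. A conjecture of Yuan and Hunt \cite{YH} was settled, for expanding maps, by the following theorem.

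\begin{Theorem}[Contreras \cite{Co}]\label{Tco}
The set $\cO$ is dense in $\Lip(X)$.
\end{Theorem}

Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended it to Axiom A systems and to $C^1$ functions. See Jenkinson \cite{Je} for a survey.

The earlier conjecture of Hunt and Ott \cite{HO} concerns families with finitely many parameters, and predicts periodicity for almost every parameter. For the doubling map and the family $\cos2\pi(x-t)$, Bousch \cite{Bou} showed that the exceptional parameters form a set of Hausdorff dimension zero. General results have been stated in terms of prevalence \cite{HSY}. A Borel subset $\cG$ of a Fr\'echet space is \emph{prevalent} if there is a compactly supported probability giving full measure to every translate of $\cG$. Prevalent sets are dense. After the work of Bochi and Zhang \cite{BZ} and of Ding, Li and Zhang \cite{DLZ} on functions with rapidly decaying variations, Hao, Koval and Li \cite{HKL} proved that $\cO$ is prevalent when $T$ is a subshift of finite type with a standard metric. Gao, Shen and Zhang \cite{GSZ} proved prevalence among analytic functions for analytic expanding maps of the circle.

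In these general theorems the successful perturbations depend on $F$. Either they are built from $F$, or they are drawn from an infinite dimensional cube with an exceptional null set which varies with $F$. We show that one direction, chosen in advance, works for all $F$.

Call $g\in\Lip(X)$ \emph{universal} if for every $k\ge1$ and all $F,f_1,\dots,f_{k-1}\in\Lip(X)$ the closed set
\begin{equation}\label{exc}
\big\{\,s\in\re^k \;\big|\; F+s_1f_1+\dots+s_{k-1}f_{k-1}+s_k\,g\notin\cO\,\big\}
\end{equation}
has Hausdorff dimension at most $k-1$.

\begin{MainThm}\label{ThmA}
Let $T$ be an expanding map of a compact metric space $X$. Then the universal functions contain a dense and prevalent $G_\delta$ subset of $\Lip(X)$.

If $X$ is a compact subset of a closed Riemannian manifold $\M$, with the induced distance, then for every $1\le r\le\infty$ the functions whose restriction to $X$ is universal contain a dense and prevalent $G_\delta$ subset of $C^r(\M)$.
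\end{MainThm}

In the second statement $T$ and $F$ are still only Lipschitz. The bound $k-1$ cannot be lowered: if the family contains two elements of $\cO$ with different periodic orbits, then the set \eqref{exc} disconnects $\re^k$. The case $k=1$ gives at once

\begin{MainCor}\label{CorB}
Let $g$ be universal.
\begin{enumerate}
\item For every $F\in\Lip(X)$ there is a closed set $Z\subset\re$ of Hausdorff dimension zero such that, on each component of $\re\setminus Z$, the functions $F+tg$ share a unique maximizing measure, and it is periodic. For $t\notin Z$ this measure is the zero temperature limit of the equilibrium states.
\item Let $V$ be a topological vector space which is continuously embedded in $\Lip(X)$ and contains $g$. Then $\cO\cap V$ is open and dense in $V$, and it has full Lebesgue measure in every line parallel to $g$.
\end{enumerate}
\end{MainCor}

Thus the response of any Lipschitz potential to the external field $g$ is locked on intervals of full measure. Part (2) contains Theorem~\ref{Tco} and the main theorem of \cite{HKL}, neither of which is used in the proof.

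Replacing $d$ by $d^\alpha$ gives the first part of Theorem~\ref{ThmA} with $F$ and $g$ both $\alpha$-H\"older. However, a Lipschitz $g$ cannot serve all H\"older functions:

\begin{MainThm}\label{ThmC}
On the full shift on two symbols there is a H\"older function $F$ such that, whenever $\Lip(g)\le1$, the function $F+g$ has a unique maximizing measure and this measure is not periodic.
\end{MainThm}

This example is in the spirit of the stable aperiodic ground states in \cite{HJXZ,JLS}. We do not know whether a universal function can always be taken real analytic, and our proof does not exhibit an explicit one.

The idea of the proof of Theorem~\ref{ThmA} is as follows. If $F\notin\cO$, then $F$ is cohomologous to a constant on a chain recurrent set $K$ which is not a periodic orbit. This forces $F$ to satisfy certain linear equations with very high precision. We show that every such $K$ imposes equations whose description is much shorter than their number of exact digits. Hence a typical $g$ violates all but a negligible part of these equations, and each one that it violates confines $t$ to a tiny interval.

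Several ingredients come from earlier work. Sub-actions are from \cite{Bou,CLT}. Cutting a periodic orbit at a close return, and comparing its gap with its distance to $K$, are methods of \cite{YH,Co,HLMXZ}. Graphs of words and frequencies of visits are used in \cite{BQ,BZ,DLZ,HKL}. Destroying a family of identities of small entropy by a random perturbation is done in \cite{GSZ}, following Tsujii \cite{Ts}. The main new step is Proposition~\ref{key}, which concerns invariant sets only and does not involve $F$.

Section~\ref{S2} introduces the equations and the way to describe them. Section~\ref{S3} contains the proof of Theorem~\ref{ThmA}. Theorem~\ref{ThmC} is proved in Appendix~\ref{app}.

\section{Preliminaries}\label{S2}

Rescale the metric so that $\diam X\le1$, and fix an integer $b\ge1$ with $\Lip(T)\le\La:=\la^{-b}$. Balls are closed, and $d_n(x,y):=\max_{0\le j<n}d(T^jx,T^jy)$. By compactness there is $0<e_0\le1$ such that the inverse branch sending $Tx$ to $x$ is always defined on $B(Tx,e_0)$, and such that $d(x,y)\le\la\,d(Tx,Ty)$ whenever $d(x,y)\le e_0$. Hence
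\begin{equation}\label{exp}
d_n(x,y)\le e_0\quad\Longrightarrow\quad d(x,y)\le\la^n d(T^nx,T^ny)\le\la^n .
\end{equation}
In particular there are finitely many periodic orbits of each period. The letters $C,c$ denote positive constants which may change from line to line. They never depend on the large parameter $L$ used below.

A \emph{$\delta$-pseudo-orbit} is a sequence with $d(Tx_j,x_{j+1})\le\delta$. We use the shadowing lemma \cite[\S2]{Co}: if $\delta<(1-\la)e_0$, there is $y$ with $d(T^jy,x_j)\le\delta/(1-\la)$ for all $j\ge0$, and $T^py=y$ if the sequence is $p$-periodic.

The \emph{gap} $\ga(P)$ of a periodic orbit $P$ is the minimum of $e_0$ and of the distances between distinct points of $P$. The period of $P$ is denoted by $|P|$.

\begin{Lemma}\label{gap}
We have $\ga(P)\ge e_0\La^{-|P|}$. If $TQ\subset Q$ and $Q\not\subset P$, then some point of $Q$ is at distance at least $\ga(P)/(\La+2)$ from $P$.
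\end{Lemma}

\begin{proof}
By \eqref{exp}, distinct points of $P$ are at $d_{|P|}$-distance larger than $e_0$. This gives the first assertion. Suppose that all iterates of $y$ are at distance less than $r=\ga(P)/(\La+2)$ from $P$, and let $x\in P$ satisfy $d(x,y)<r$. The point of $P$ nearest to $Ty$ is within $(\La+1)r<\ga(P)$ of $Tx$, so it equals $Tx$. By induction $d(T^nx,T^ny)<r$ for all $n$, and so $y=x$.
\end{proof}

\begin{Lemma}\label{split}
There is a constant $c_1$ with the following property. Let $P$ be a periodic orbit of period $p$ which lies within $\delta$ of a set $K$ and has two distinct points at distance at most $\delta$. If $\delta p^{c_1}<(1-\la)e_0$, then there are two distinct periodic orbits within $\delta p^{c_1}$ of $K$ whose periods add up to at most $p$.
\end{Lemma}

\begin{proof}
Put $2^{c_1}=3/(1-\la)$ and argue by induction on $p$. Let the two points be $x$ and $T^nx$, with $0<n<p$. They cut $P$ into two periodic $\delta$-pseudo-orbits. These are shadowed by points $y=T^ny$ and $y'=T^{p-n}y'$, whose orbits lie within $2^{c_1}\delta$ of $K$, and $d(y,y')\le2^{c_1}\delta$.

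If $y=y'$, the whole orbit of $x$ stays $e_0$-close to that of $y$. Then $x=y=T^nx$, which is false. So $y\ne y'$. If their orbits are distinct we are done. Otherwise their common orbit has period at most $p/2$, and we apply the induction hypothesis to it with $2^{c_1}\delta$ in place of $\delta$.
\end{proof}

A nonempty compact set $K$ with $TK\subset K$ is \emph{chain recurrent} if, for every $\delta>0$, each of its points lies on a periodic $\delta$-pseudo-orbit in $K$. By Poincar\'e recurrence, the support of an invariant probability is chain recurrent. Let $\cK$ be the family of chain recurrent sets which are not a single periodic orbit.

\begin{Lemma}\label{Kcomp}
The family $\cK$ is compact in the Hausdorff topology. If $F\in\Lip(X)\setminus\cO$, there are $K\in\cK$ and $u\in\Lip(X)$ such that
\begin{equation}\label{cob}
F=u\circ T-u+\beta(F)\ \text{ on }K,\qquad \Lip(u)\le C\|F\|,
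\end{equation}
where $C$ depends only on $T$.
\end{Lemma}

\begin{proof}
Chain recurrence passes to Hausdorff limits. By Lemma~\ref{gap}, periodic orbits are isolated among chain recurrent sets. So $\cK$ is compact.

For $F\in\Lip(X)$ consider the usual sub-action
$$
u(x):=\sup\Big\{\sum_{0\le j<n}\big(F(T^jy)-\beta(F)\big)\;\Big|\;n\ge0,\ T^ny=x\Big\}.
$$
Fix a finite cover of $X$ by sets of diameter less than $(1-\la)e_0$. Cut an orbit segment at its last visit to a set containing its first point, and repeat with what follows. This splits the segment into a bounded number of single points and of periodic pseudo-orbits with one jump. By shadowing and \eqref{exp}, each piece contributes at most $C\|F\|$. Thus $0\le u\le C\|F\|$. Pulling back along inverse branches gives $|u(x)-u(x')|\le C\Lip(F)\,d(x,x')$ when $d(x,x')\le e_0$. Hence $\Lip(u)\le C\|F\|$. Since $F\le u\circ T-u+\beta(F)$, equality holds on the support of each maximizing measure.

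Let $F\notin\cO$. We are done if one of these supports is not a periodic orbit. Otherwise, by convexity, $F$ has only one maximizing measure, carried by a periodic orbit $P$. There are $F_n\to F$ with maximizing measures $\mu_n$ such that $K_n:=\supp\mu_n\ne P$. Along a subsequence $K_n\to K$ and the sub-actions of $F_n$ converge uniformly, so \eqref{cob} holds on $K$. If $K$ were a periodic orbit it would be maximizing for $F$. Then $K=P$, and $K_n=P$ for large $n$. Therefore $K\in\cK$.
\end{proof}

\subsection*{Charges}
A \emph{charge} is a finitely supported signed measure $D$ on $X$ of total mass zero. Write $D(f)=\int f\,dD$ and $W(D):=\sup\{|D(f)| : \Lip(f)\le1\}$. For $K\in\cK$ let $|D|_K$ be the supremum of $|D(f)|$ over the functions $f$ with $\Lip(f)\le1$ such that
$$
f=u\circ T-u+a\ \text{ on }K,\quad\text{for some }a\in\re\text{ and some }u\text{ with }\Lip(u)\le1 .
$$
This is a seminorm in $D$. By the Arzel\`a--Ascoli theorem it is upper semicontinuous in $K$. The function $f-(u\circ T-u+a)$ is $(\La+2)$-Lipschitz and vanishes on $K$. Therefore
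\begin{equation}\label{dev}
|D|_K\le W(D),\qquad |D|_K\le W(T_*D-D)+(\La+2)\int d(x,K)\,d|D| .
\end{equation}

\subsection*{Test functions}
Let $E$ be $\Lip(X)$ or $C^r(\M)$. Let $\|\cdot\|_E$ be a positive multiple of its norm or, if $r=\infty$, of a $C^j$ norm with $j\ge1$. We call such norms \emph{admissible}. Then $\Lip(f)\le C\|f\|_E$, and there is an integer $\kappa\ge1$ such that for all small $\rho>0$:
\begin{itemize}
\item[(T1)] If $A,B\subset X$ are at distance at least $\rho$, there is $\chi\in E$ with $0\le\chi\le1$, $\chi|_A=1$, $\chi|_B=0$ and $\|\chi\|_E\le C\rho^{-\kappa}$.
\item[(T2)] If $d(x,y)\le\rho/2$, there is $\psi\in E$ vanishing outside $B(x,\rho)$ with $\psi(y)-\psi(x)=d(x,y)$, $\Lip(\psi)\le C$ and $\|\psi\|_E\le C\rho^{-\kappa}$.
\end{itemize}
In $\Lip(X)$ take $\chi=\max\{0,1-d(\cdot,A)/\rho\}$, and let $\psi$ be the positive part of $\min\{d(\cdot,x),\rho-d(\cdot,x)\}$. On $\M$, obtain $\chi$ by mollification, and let $\psi$ be a linear function of normal coordinates at $x$ multiplied by a cutoff. For a charge $D$ put
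$$
\|D\|_*:=\sup\{|D(f)| : \|f\|_E\le1\}\le C\,W(D).
$$

\subsection*{Codes}
We now fix a countable list of charges, with weights which measure the length of their description. Put $\e:=e_0/20$. Refining a finite cover of diameter at most $\e$, we find finite sets $X_m\subset X$ with $|X_m|\le C^m$ which are $\e$-dense for $d_m$.

A point $x$ \emph{follows} a word $\om=a_0\dots a_{n-1}$ with letters in $X_m$ if $d_m(T^{jm}x,a_j)\le3\e$ for all $j<n$. Two points following $\om$ are at $d_{nm}$-distance at most $6\e$. Choose a point $z(\om)$ which follows $\om$, or any point if there is none.

A \emph{code} $i$ consists of an integer $m\ge1$, a nonempty set $A\subset X_m$, four possibly empty words $\om_1,\dots,\om_4$ with letters in $A$, an integer $J\ge1$, and integers $0\le a_s\le b_s$ and $c_s,c_s'$ for $1\le s\le J$. With $z=z(\om_1\om_2\om_4)$ and $z'=z(\om_1\om_3\om_4)$ it defines
\begin{equation}\label{form}
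D_i=\sum_{s=1}^{J}\ \sum_{a_s\le j<b_s}\big(c_s\,\delta_{T^jz}+c'_s\,\delta_{T^jz'}\big).
\end{equation}
We keep only the codes for which $D_i$ has total mass zero. The \emph{weight} of the code is
$$
q_i:=|X_m|^{-|A|}\;|A|^{-(|\om_1|+\dots+|\om_4|)}\;\prod_n\,(|n|+3)^{-2},
$$
where $n$ runs over the list formed by $m$, $|A|$, the four lengths, $J$ and all $a_s,b_s,c_s,c'_s$. Summing over one datum at a time, and using $\sum_{n\in\Z}(|n|+3)^{-2}<1$, we get $\sum_iq_i\le1$. We regard $q$ as a measure on the set of codes.

For $K\in\cK$ let $N(n)$ be the least number of sets of $d_n$-diameter at most $\e$ needed to cover $K$. It is nondecreasing and submultiplicative. So $h:=\lim\frac1n\log N(n)$ exists and $N(n)\ge e^{hn}$. For every $m$ there is a set $A_m\subset X_m$ such that
\begin{equation}\label{Am}
|A_m|\le N(m),\qquad d_m(x,A_m)\le2\e\quad\text{for all }x\in K.
\end{equation}

\section{Proof of Theorem~\ref{ThmA}}\label{S3}

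The theorem is a consequence of the following proposition.

\begin{Proposition}\label{key}
For each admissible norm there is a countable family $\Psi$ in $E$, with $\sum_{\psi\in\Psi}\|\psi\|_E\le1$, which has the following property. Write $[D]:=\sup_{\psi\in\Psi}|D(\psi)|$. Then for every $K\in\cK$ and $\eta>0$ there are arbitrarily large integers $n$ such that
$$
q\big\{\,i\;\big|\;|D_i|_K<\la^n[D_i]\,\big\}>\la^{\eta n}.
$$
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{ThmA}, assuming Proposition~\ref{key}]
If $\cK$ is empty then $\cO=\Lip(X)$ and there is nothing to prove. Let $\|\cdot\|_j$ be the norm of $E$, or the $C^j$ norm if $E=C^\infty(\M)$.

For $j\ge4$ apply Proposition~\ref{key} to the norm $2^j\|\cdot\|_j$, with $\eta=1/j$. For a given $K$, its conclusion holds with some $n\ge j$ using only finitely many codes and finitely many elements of $\Psi$. By upper semicontinuity the same choices work in a neighborhood of $K$. Since $\cK$ is compact, we obtain a finite set of integers $\cN_j\subset[j,\infty)$, a finite set of codes $I_j$, and a finite family $\Psi_j$ with $\sum_{\Psi_j}\|\psi\|_j\le2^{-j}$, such that
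\begin{equation}\label{stage}
\forall K\in\cK\quad\exists n\in\cN_j\qquad q\big\{\,i\in I_j\;\big|\;|D_i|_K<\la^n[D_i]_j\,\big\}>\la^{n/j}.
\end{equation}
Here $[D]_j:=\max_{\Psi_j}|D(\psi)|$. We may assume that $[D_i]_j>0$ for all $i\in I_j$.

Say that $g\in E$ is \emph{$j$-good} if
\begin{equation}\label{good}
\forall n\in\cN_j\qquad q\big\{\,i\in I_j\;\big|\;|D_i(g)|\le\la^{n/2}[D_i]_j\,\big\}<\tfrac12\la^{n/j}.
\end{equation}
This is an open condition. So the set $\cG$ of functions which are $j$-good for infinitely many $j$ is a $G_\delta$.

\smallskip
\emph{The set $\cG$ is prevalent, and hence dense.} Let $G=\sum_j\sum_{\psi\in\Psi_j}t_{j,\psi}\,\psi$, where the $t_{j,\psi}$ are independent and uniform in $[-1,1]$. The series converges in $E$ uniformly in the coefficients, so the law of $G$ has compact support. Fix $g_0\in E$ and $i\in I_j$. Conditioning on all coefficients except that of a function realizing $[D_i]_j$, we see that $|D_i(g_0+G)|\le\la^{n/2}[D_i]_j$ has probability at most $\la^{n/2}$. By Markov's inequality, $g_0+G$ fails to be $j$-good with probability at most $\sum_{n\ge j}2\la^{n/4}$. This is summable in $j$, and the Borel--Cantelli lemma gives $g_0+G\in\cG$ almost surely.

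\smallskip
\emph{Every $g\in\cG$ is universal.} Let $F_s$ be the family in \eqref{exc}, and let $Z$ be the intersection of the set \eqref{exc} with a ball. By Lemma~\ref{Kcomp}, for each $s\in Z$ there is $K\in\cK$ such that $|D(F_s)|\le C|D|_K$ for all charges $D$, with $C$ independent of $s$.

Suppose that $g$ is $j$-good. By \eqref{stage} and \eqref{good}, $Z=\bigcup_{n\in\cN_j}Z_n$, where each $s\in Z_n$ satisfies
$$
|D_i(F_s)|\le C\la^n[D_i]_j\quad\text{and}\quad|D_i(g)|>\la^{n/2}[D_i]_j
$$
for a set of codes of weight at least $\frac12\la^{n/j}$. For these codes the affine function $s\mapsto D_i(F_s)$ has gradient of length at least $|D_i(g)|$. So $s$ lies within $C\la^{n/2}$ of the hyperplane $H_i$ where this function vanishes.

Take a maximal $\la^{n/2}$-separated subset of $Z_n$. At most $C\la^{-n(k-1)/2}$ of its points are within $C\la^{n/2}$ of a given hyperplane. Summing over the codes with the weights $q_i$, we find that it has at most $C\la^{-n(k-1)/2-n/j}$ points. Let $\alpha>k-1$. We have covered $Z$ by balls for which the sum of the $\alpha$-th powers of the radii is at most
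$$
C\sum_{n\ge j}\la^{n\left(\frac{\alpha-k+1}{2}-\frac1j\right)},
$$
with $C$ independent of $j$. This tends to $0$ as $j\to\infty$. Hence $Z$ has Hausdorff dimension at most $k-1$.
\end{proof}

It remains to prove Proposition~\ref{key}. The family $\Psi$ has two parts, each of total norm at most $\frac12$.

First, for each code $i$ we include a function $f_i$ with $\|f_i\|_E\le q_i/2$ and $|D_i(f_i)|\ge q_i\|D_i\|_*/4$. Thus
\begin{equation}\label{own}
[D_i]\ge\tfrac14\,q_i\,\|D_i\|_* .
\end{equation}

Second, by \eqref{exp} the space $X$ has a $\la^l/4$-dense subset with at most $C^l$ points. For each large integer $l$ and each point $x$ of this subset, (T1) gives a function $0\le\chi\le1$ which equals $1$ on $B(x,\la^l/4)$ and $0$ outside $B(x,\la^l/2)$. We include $\la^{\kappa_1l}\chi$, where the integer $\kappa_1$ is so large that the norms of all these functions add up to at most $\frac12$.

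Fix $K\in\cK$. We distinguish two cases according to the growth of $N(n)$.

\subsection{Sets of large complexity}\label{large}
Suppose that $n^{-1/5}\log N(n)$ is unbounded. Given $\eta>0$, fix $m$ with $N(m)\le e^{(h+\eta)m}$, and let $A=A_m$. Let $L$ be a large multiple of $4\kappa_1m$, and put $l=L/(4\kappa_1)$.

Let $S$ be a maximal subset of $K$ whose points are at mutual $d_{32L}$-distance larger than $10\e$. The corresponding balls cover $K$ and have $d_{32L}$-diameter at most $e_0$. So \eqref{exp} and submultiplicativity give
$$
|S|\ge N(32L-C)\ge c\,N(32L).
$$
Partition $K$ into $N(L)$ cells of $d_L$-diameter at most $\e$. By \eqref{Am}, all points of a cell follow a common word over $A$ of length $L/m$. For $x\in S$, let $\om_1(x)$ and $\om_4(x)$ be the words of the cells of $x$ and of $T^{31L}x$. Let $\om(x)$ be a word over $A$ of length $30L/m$ followed by $T^Lx$. Then $x$ follows $\om_1(x)\om(x)\om_4(x)$, so this word determines $x$ within $S$.

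Call a pair $(x,x')\in S\times S$ \emph{linked} if $x,x'$ are in the same cell and $T^{31L}x,T^{31L}x'$ are in the same cell. By the Cauchy--Schwarz inequality there are at least $|S|^2/N(L)^2$ linked pairs. Call a linked pair \emph{bad} if each $T^jx$ with $0\le j<31L$ is within $\la^l$ of some $T^{j'}x'$ with $0\le j'<31L$.

Points within $\la^l$ of each other stay $\e$-close for $\lfloor l/2b\rfloor$ iterates. For a bad pair, record $j'$ whenever $j$ is a multiple of $\lfloor l/2b\rfloor$. The number of entries is bounded independently of $L$. Given $x'$, two points $x$ with the same record are at $d_{32L}$-distance at most $2\e$, so they coincide. Hence there are at most $|S|L^{B_0}$ bad pairs, for a constant $B_0$.

There are arbitrarily large multiples $L$ of $4\kappa_1m$ such that
$$
N(32L)\ge L^{B_0+1}N(L)^2 .
$$
Indeed, otherwise induction gives $\log N(32^jL_0)=O(2^j)$ for some $L_0$, and then $\log N(n)=O(n^{1/5})$. For such $L$, at least $|S|^2/(2N(L)^2)$ linked pairs are not bad.

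To each of these pairs associate the code $i$ with words $\om_1(x),\om(x),\om(x'),\om_4(x)$ and charge $D_i=\sum_{j<31L}(\delta_{T^jz}-\delta_{T^jz'})$. Different pairs give different codes. Compare $D_i$ with $D=\sum_{j<31L}(\delta_{T^jx}-\delta_{T^jx'})$. By \eqref{exp},
$$
W(D_i-D)\le62L\la^L,\qquad W(T_*D-D)\le2\la^L .
$$
So $|D_i|_K\le64L\la^L$ by \eqref{dev}. Since the pair is not bad, one of the functions $\chi$ of scale $\la^l$ equals $1$ at some $T^jx$ and vanishes at all $T^{j'}x'$. Therefore
$$
[D_i]\ge\la^{\kappa_1l}-CL\la^L\ge\tfrac12\la^{L/4},
$$
and $|D_i|_K<\la^{L/2}[D_i]$ for large $L$.

Each of these codes has weight at least $cL^{-C}e^{-62(h+\eta)L}$. For large $L$ their number is at least $c\,e^{64hL-2(h+\eta)L}$. So their total weight is at least $cL^{-C}e^{-64\eta L}$. Since $\eta$ is arbitrary, Proposition~\ref{key} holds for $K$, with $n=L/2$.

\subsection{Sets of small complexity}\label{small}
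From now on $\log N(n)=O(n^{1/5})$. Here one code will suffice. Given $0<\theta<1$ and a large real number $L$, call a charge $D$ a \emph{$(\theta,L)$-witness} if:
\begin{itemize}
\item[(a)] it has the form \eqref{form}, with $z,z'$ replaced by points $y,y'$ whose forward orbits stay within $\la^{\theta L}$ of $K$, with $J\le\log L$, and with all $a_s,b_s,|c_s|,|c'_s|$ at most $L\log^3L$;
\item[(b)] $\|D\|_*\ge\la^L$ and $|D|_K\le\la^{\theta L}\|D\|_*$.
\end{itemize}

\begin{Proposition}\label{wit}
There is $\theta>0$ such that $(\theta,L)$-witnesses exist for arbitrarily large $L$.
\end{Proposition}

Let us first deduce Proposition~\ref{key}. Take a witness $D$, and let $m=\lceil\log^4L\rceil$ and $A=A_m$. Then $\log|A|=O(\log^{4/5}L)$, and in particular $|A|=L^{o(1)}$. Since $\La^m\la^{\theta L}\le\e$, the points $y,y'$ follow words $\om_2,\om_3$ over $A$ of length $\lceil(L\log^3L+3L)/m\rceil$. Let $i$ be the code formed by these words, empty words $\om_1,\om_4$, and the integers of $D$. Its weight satisfies
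$$
-\log q_i\le Cm|A|+C\,\frac{L\log^3L}{m}\,\log^{4/5}L+C\log^2L=o(L).
$$
By \eqref{exp}, corresponding atoms of $D$ and $D_i$ are within $\la^{3L}$ of each other. So $W(D-D_i)\le\la^{5L/2}$. By (b), $\|D_i\|_*\ge\frac12\|D\|_*$ and $|D_i|_K\le2\la^{\theta L}\|D\|_*$. Now \eqref{own} gives
$$
|D_i|_K\le16\,q_i^{-1}\la^{\theta L}[D_i]<\la^n[D_i],\qquad n:=\lfloor\theta L/2\rfloor .
$$
Also $q_i>\la^{\eta n}$ for large $L$. This proves Proposition~\ref{key}.

\smallskip
We turn to the proof of Proposition~\ref{wit}. For real $t\ge1$, let $\si(t)$ be the least value of $|P|+|P'|$ over pairs of distinct periodic orbits which lie within $\la^t$ of $K$. Put $\si(t)=\infty$ if there is no such pair. The function $\si$ is nondecreasing and lower semicontinuous. There are two possibilities, treated in \S\ref{few} and \S\ref{two}.

\subsection{The case $\si(t)/(t\log^2t)\to\infty$}\label{few}
In this case $L$ is an integer. The set $K$ is covered by $e^{o(n)}$ sets of diameter at most $\la^n$. So for $x\in K$ the set $\{d(x,y):y\in K\}$ has Lebesgue measure zero, and $x$ has arbitrarily small clopen neighborhoods in $K$. Fix a finite clopen partition of $K$ of diameter at most $e_0$, and code the orbits in $K$ by their itineraries. Cylinders of length $L$ have diameter at most $\la^L$, and they are at mutual distance at least $c\La^{-L}$.

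Let $G_L$ be the directed graph whose vertices and edges are the words of lengths $L$ and $L+1$ which occur in these itineraries. By chain recurrence, every edge lies on a simple cycle. Choosing a point in the cylinder of each edge turns a path into a $\la^L$-pseudo-orbit in $K$. For large $L$, a shadowing orbit determines the letters of the path. So distinct simple cycles are shadowed by distinct periodic orbits. Thus, for large $L$,
\begin{equation}\label{cyc}
G_L\text{ has two simple cycles of length}\le n\quad\Longrightarrow\quad\si(L/2)\le2n .
\end{equation}

\begin{Claim}\label{bigon}
For infinitely many $L$ there are two distinct paths in $G_L$ with $n_L:=\lceil L\log^2L\rceil$ edges, the same first vertex and the same last vertex.
\end{Claim}

\begin{proof}
The lengths of the simple cycles in the graphs $G_L$ are unbounded. Otherwise, by \eqref{cyc}, $G_L$ would consist of one cycle of bounded length for all large $L$, and $K$ would be a periodic orbit.

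Suppose that the claim fails for all $L\ge L_0$. Take a simple cycle of very large length $p$ in some $G_{L_1}$ with $L_1>L_0$. Consider the shift-invariant probability on the periodic sequence which it spells, and let $H(L)$ be the entropy of its distribution of words of length $L$. Then $H(L_1)=\log p$.

For $L_0\le L<L_1$, the distribution of words of length $L+1$ defines a stationary Markov chain on $G_L$. Its random path with $n_L$ edges has entropy $H(L)+n_L\big(H(L+1)-H(L)\big)$. This path is determined by its two endpoints, so its entropy is at most $2H(L)$. Hence $H(L+1)\le(1+1/n_L)H(L)$, and
$$
\log p\le H(L_0)\prod_{L\ge L_0}(1+1/n_L).
$$
The product converges, and $H(L_0)$ is at most the logarithm of the number of vertices of $G_{L_0}$. This is impossible for large $p$.
\end{proof}

Take two such paths, with $L$ large, and write $n=n_L$ and $l=\lfloor L/(4\kappa b)\rfloor$. Keeping the first $l+1$ letters of each edge, we get two paths in $G_l$. They start at the same vertex. They are distinct, because the two words spelled in $G_L$ differ before their last $L$ letters.

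These paths in $G_l$ do not use every edge the same number of times. Suppose they did. At their first disagreement they leave a vertex by different edges. Each path must later use the edge taken by the other, and so it returns to that vertex. Then the two edges lie on two distinct simple cycles of length at most $n$. By \eqref{cyc}, $\si(l/2)\le2n=O(l\log^2l)$, contrary to our hypothesis.

Fix an edge of $G_l$ which is used unequally. By (T1) there is $\chi\in E$ which equals $1$ on its cylinder and $0$ on the rest of $K$, with $\|\chi\|_E\le C\la^{-L/4}$. Turn the two paths in $G_L$ into pseudo-orbits $(x_j)$ and $(x'_j)$ with $x_n=x'_n$, and continue them by the true orbit of this point. Let $y,y'$ shadow them, and put $D=\sum_{j<n}(\delta_{T^jy}-\delta_{T^jy'})$.

By \eqref{dev}, $|D|_K\le Cn\la^L$. The sum $\sum_{j<n}(\chi(x_j)-\chi(x'_j))$ is a nonzero integer, and it differs from $D(\chi)$ by at most $Cn\la^{3L/4}$. So $\|D\|_*\ge c\la^{L/4}$, and $D$ is a $(\frac12,L)$-witness.

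\subsection{The case $\liminf\si(t)/(t\log^2t)<\infty$}\label{two}
Take $t_j\to\infty$ with $\si(t_j)\le Ct_j\log^2t_j$, and let $L$ minimize $\si(t)/t^2$ on $[1,t_j]$. Since $\si\ge2$, we have $L\to\infty$ as $j\to\infty$. Since $t^{-1}\log^2t$ is eventually decreasing, we obtain arbitrarily large $L$ such that
\begin{equation}\label{minL}
\si(L)\le CL\log^2L,\qquad \si(t)\ge(t/L)^2\,\si(L)\quad\text{for }1\le t\le L .
\end{equation}
Let $P,P'$ realize $\si(L)$, with periods $p\le p'$. We use the constants
$$
R=400\kappa^2(30\kappa^2b+2),\quad B=13\kappa b^2,\quad M=\kappa B+2b+3,\quad\theta=\frac1{63\kappa bM^R},
$$
and we write $\ell=L/(2\kappa)$. Suppose that $L$ is large and that there is no $(\theta,L)$-witness. We will reach a contradiction in five steps.

\medskip
\emph{Step 1. Periodic orbits near $K$ are long.} Let $3\theta L\le t\le L$, and let $Q$ be a periodic orbit within $\la^t$ of $K$ with $|Q|\le\si(L)$. We claim that
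\begin{equation}\label{smallgap}
\ga(Q)\le\la^{t/(2\kappa)} .
\end{equation}
Suppose not. Choose $Q'\in\{P,P'\}$ different from $Q$, and put
$$
D=|Q|\sum_{x\in Q'}\delta_x-|Q'|\sum_{x\in Q}\delta_x .
$$
This charge is invariant, so $|D|_K\le C\si(L)^2\la^t$. Lemma~\ref{gap} and (T1) give $0\le\chi\le1$ which vanishes on $Q$, equals $1$ at a point of $Q'$, and has $\|\chi\|_E\le C\la^{-t/2}$. So $\|D\|_*\ge c\la^{t/2}$, and $D$ is a witness. This proves \eqref{smallgap}.

By Lemma~\ref{gap} it follows that $|Q|\ge t/(3\kappa b)$. Applied to $P$ with $t=L$, this gives $\si(L)\ge L/(3\kappa b)$. So the restriction on $|Q|$ can be dropped: for $3\theta L\le t\le L$,
\begin{equation}\label{long}
\text{every periodic orbit within $\la^t$ of $K$ has period at least }\frac{t}{3\kappa b}.
\end{equation}

\medskip
\emph{Step 2. The gaps of $P$ and $P'$.} Let $\ell/5\le t\le L$. Let $Q$ be a periodic orbit within $\la^t$ of $K$, with $|Q|\le\si(L)$ and $\ga(Q)\le\la^t$. Lemma~\ref{split} gives $\si(t-C\log L)\le|Q|$. So by \eqref{minL},
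\begin{equation}\label{close}
|Q|\ge\big((t/L)^2-o(1)\big)\,\si(L)\qquad\text{as }L\to\infty .
\end{equation}
Since $p\le\si(L)/2$, this shows that $\ga(P)>\la^{0.8L}$. On the other hand $\ga(P)\le\la^{\ell}$ by \eqref{smallgap}, so \eqref{close} gives $p\ge\si(L)/(5\kappa^2)$. Then $p'\le(1-1/(5\kappa^2))\,\si(L)$, and \eqref{close} with $t=L$ shows that $\ga(P')>\la^L$.

\medskip
\emph{Step 3. A ball of radius $\la^{\ell/4}$ contains at most $R$ points of $Y:=P\cup P'$.} Let $Q\in\{P,P'\}$, and let $x\in Q$ be in the ball. Call $n$ a \emph{short return} if $0<n<|Q|/(200\kappa^2)$ and $T^nx$ is in the ball. The segment $x,\dots,T^{n-1}x$ is then a periodic pseudo-orbit. It is shadowed, within $C\la^{\ell/4}$, by a point $y_n=T^ny_n$ whose orbit lies within $\la^{\ell/5}$ of $K$.

All short returns give the same point $y_n$. Indeed, note that $(\ell/5L)^2=1/(100\kappa^2)$. Two such points on distinct orbits would contradict \eqref{minL} at $t=\ell/5$. Two distinct such points on the same orbit would contradict \eqref{close} at $t=\ell/5$.

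Let $n_0$ be the least period of this point. It divides every short return, and $n_0\ge L/(30\kappa^2b)$ by \eqref{long}. If $n>n_0$ is a short return, then $d_{n-n_0}(x,T^{n_0}x)\le e_0$ and $x\ne T^{n_0}x$. Since $\ga(Q)>\la^L$, \eqref{exp} gives $n-n_0<L$. So $x$ has at most $30\kappa^2b+1$ short returns. Divide a period of $Q$ into $200\kappa^2$ half-open intervals of equal length, and apply this bound to the first visit in each interval. The assertion follows.

An \emph{$r$-cluster} is a class of the equivalence relation on $Y$ generated by $d(y,y')\le r$. By Step 3, if $r\le\la^{\ell/2}$ then every $r$-cluster has at most $R$ points, and so its diameter is at most $Rr$.

\medskip
\emph{Step 4. A short cycle.} Let $w=p\sum_{x\in P'}\delta_x-p'\sum_{x\in P}\delta_x$. This is an invariant charge with integer values. Write $\sep(A)=d(A,Y\setminus A)$ and
$$
r_0:=\max\{\,\sep(A)\;|\;A\subset Y,\ w(A)\ne0\,\}.
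$$
We claim that
\begin{equation}\label{r0}
\la^{0.9L}\le r_0\le\la^\ell .
\end{equation}
By Step 2 and Lemma~\ref{gap}, some point of $P'$ is at distance at least $c\la^{0.8L}$ from $P$. Its $\la^{0.9L}$-cluster has diameter at most $\si(L)\la^{0.9L}$, so it is contained in $P'$. This gives the lower bound. If the upper bound failed, (T1) would give $\|w\|_*\ge c\la^{L/2}$. Since $|w|_K\le C\si(L)^2\la^L$, the charge $w$ would be a witness.

Intersecting a set which realizes $r_0$ with a suitable $r_0$-cluster, we get $A\subset Y$ with
$$
w(A)\ne0,\qquad\sep(A)\ge r_0,\qquad\diam A\le Rr_0 .
$$
The map $T$ permutes $Y$. For $y\in Y$ and $t\in\Z$ write $y_t=T^ty\in Y$. Put $s=\lfloor\ell/(10b)\rfloor$ and $r_1=\la^{\ell/2}$, so that
\begin{equation}\label{tube}
R\La^{2s}r_0\le r_1 .
\end{equation}
Thus $T^sA$ lies in one $r_1$-cluster. Let $S$ be the set of $y\in Y$ such that $y_s$ belongs to this cluster. Then $|S|\le R$.

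For $t\le s$ and $y,y'\in S$, write $y\sim_ty'$ if $d(y_j,y'_j)\le e_0$ for all $t\le j\le s$. In that case, by \eqref{exp},
\begin{equation}\label{join}
d(y_j,y'_j)\le\la^{j'-j}\,d(y_{j'},y'_{j'})\le Rr_1\qquad\text{for }t\le j\le j'\le s .
\end{equation}
So $\sim_t$ is an equivalence relation. It becomes coarser as $t$ increases, so it changes at most $R-1$ times. Hence for one of the $R$ numbers $\tau=\lfloor s/M^R\rfloor M^j$, $0\le j<R$, the relation $\sim_t$ is constant on $[\tau,M\tau]$ and also constant on $[-M\tau,-\tau]$. Note that
$$
3\theta L\le\tau,\qquad M\tau\le s\le L/20 .
$$

By \eqref{tube}, the set $A$ lies in one class $S'$ of $\sim_\tau$. We partition $S'$ in two ways. The \emph{past classes} are the classes of $\sim_{-\tau}$. Two points $y,y'$ are in the same \emph{future class} if $y_{M\tau}$ and $y'_{M\tau}$ are in the same $r_0$-cluster.

Every past class and every future class has $w$-measure zero. To see this, let $y\in S'$ and $y'\in Y$.
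\begin{itemize}
\item If $d(y_{-\tau},y'_{-\tau})\le r_0$, then \eqref{tube} gives $y'\in S$ and $y'\sim_{-\tau}y$. So the image of a past class at time $-\tau$ is at distance larger than $r_0$ from the rest of $Y$.
\item If $y'_{M\tau}$ is in the $r_0$-cluster of $y_{M\tau}$, then \eqref{tube} gives $y'\in S$ and $y'\sim_{M\tau}y$. Hence $y'\sim_\tau y$ and $y'\in S'$. So the image of a future class at time $M\tau$ is a whole $r_0$-cluster.
\end{itemize}
In both cases the definition of $r_0$ and the invariance of $w$ give measure zero.

Form the bipartite multigraph whose edges are the points of $S'$, each joining its past class to its future class. The sum of $w$ over the edges at any vertex is zero. So $w|_{S'}$ is a linear combination of simple cycles, each carrying the signs $\pm1$ alternately.

Some past class $\Pi$ has $w(A\cap\Pi)\ne0$. Therefore some simple cycle passes through $\Pi$ by two edges of which exactly one is in $A$. Write this cycle as $x^1,y^1,\dots,x^\nu,y^\nu$, with $\nu\le R$ and indices modulo $\nu$. Here $x^i$ and $y^i$ share a past class, these $\nu$ past classes are distinct, and $y^i$ and $x^{i+1}$ share a future class. Put
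$$
r:=\max_i\,d(x^i_\tau,y^i_\tau),
$$
and number the cycle so that the maximum is attained at $i=1$. The two edges at $\Pi$ are at distance at least $\sep(A)$ at time $0$. So \eqref{join} gives $r\ge r_0$.

\medskip
\emph{Step 5. The cycle gives a witness.} Consider the charge
$$
D=\sum_{i=1}^{\nu}\ \sum_{-M\tau\le t<\tau}\big(\delta_{x^i_t}-\delta_{y^i_t}\big).
$$
It satisfies condition (a). Since $x^i\sim_{-M\tau}y^i$ and $y^i\sim_\tau x^{i+1}$, \eqref{join} gives
\begin{equation}\label{dip}
d(x^i_t,y^i_t)\le\la^{\tau-t}r\quad(-M\tau\le t\le\tau),\qquad d(y^i_\tau,x^{i+1}_\tau)\le\la^{(M-1)\tau}Rr_0 .
\end{equation}
We have
$$
T_*D-D=\sum_i\big(\delta_{x^{i+1}_\tau}-\delta_{y^i_\tau}\big)-\sum_i\big(\delta_{x^i_{-M\tau}}-\delta_{y^i_{-M\tau}}\big).
$$
Using \eqref{dev} and \eqref{dip}, and then $r\ge\la^{0.9L}$ and $M\tau\le L/20$, we obtain
\begin{equation}\label{upper}
|D|_K\le2R^2\la^{(M-1)\tau}r+CL\la^L\le3R^2\la^{(M-1)\tau}r .
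\end{equation}

To bound $\|D\|_*$ from below, let $\rho=\la^{B\tau}$. Since $B\tau\le s\le\ell/10$, we have $Rr_1\le\rho/2$. Apply (T2) to $x=x^1_{-\tau}$ and $y=y^1_{-\tau}$, obtaining $\psi$. The term $(i,t)=(1,-\tau)$ of $D(\psi)$ has absolute value $d(x,y)\ge\la^{2b\tau}r$. By \eqref{dip}, the terms with $t\le-2b\tau$ add up to at most $C\la^{(2b+1)\tau}r$.

We show that all the remaining terms vanish. By \eqref{join}, it is enough to prove that
$$
d(x^i_t,x)>2\rho\qquad\text{if }-2b\tau<t<\tau\text{ and }(i,t)\ne(1,-\tau).
$$
If $t=-\tau$, then $x^i$ and $x^1$ lie in different past classes of $S'$. So they are more than $e_0$ apart at some time in $[-\tau,\tau)$, and $d(x^i_{-\tau},x)\ge e_0\la^{2b\tau}>2\rho$.

Now suppose that $t\ne-\tau$ and $d(x^i_t,x)\le2\rho$. Apply $T^n$ with $n=(2b+1)\tau$. Then $\tau\le t+n\le s$, so $x^i_{t+n}$ is within $Rr_1$ of $x^1_{t+n}$. Since $b(2b+1)\le B/4$,
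$$
d(x^1_{t+n},x^1_{n-\tau})\le Rr_1+2\rho\La^n\le3\la^{3B\tau/4}.
$$
Close the orbit of $x^1$ between these two times. Shadowing gives a periodic orbit within $\la^{B\tau/2}$ of $K$, of period at most $|t+\tau|\le2b\tau$. But by \eqref{long} its period is at least $B\tau/(6\kappa b)>2b\tau$. This is impossible.

We conclude that $|D(\psi)|\ge\frac12\la^{2b\tau}r$. Therefore
$$
\|D\|_*\ge c\,\la^{(2b+\kappa B)\tau}r=c\,\la^{(M-3)\tau}r\ge\la^L .
$$
Together with \eqref{upper}, this gives $|D|_K\le C\la^{2\tau}\|D\|_*\le\la^{\theta L}\|D\|_*$. So $D$ is a $(\theta,L)$-witness, which is the desired contradiction.

This completes the proof of Proposition~\ref{wit}, and with it those of Proposition~\ref{key} and Theorem~\ref{ThmA}. \qed

\appendix

\section{H\"older functions}\label{app}

Here we prove Theorem~\ref{ThmC}. Let $T$ be the shift on $X=\{0,1\}^{\na}$, with $d(x,y)=2^{-\min\{i\ge0\,:\,x_i\ne y_i\}}$. Consider the substitution
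$$
\varsigma(0)=0011,\qquad\varsigma(1)=0101 .
$$
Let $\om=\lim_n\varsigma^n(0)$, and let $K$ be the closure of its orbit. For each $n$, the sequence $\om$ is a concatenation of the two words $\varsigma^n(0)$ and $\varsigma^n(1)$, which we call \emph{$n$-blocks}.

The word $111$ does not occur in $\om$. So every subword of length $16$ contains $00$, and $00$ occurs only at multiples of $4$. Thus a subword of length $16$ determines its position modulo $4$. Undoing the substitution, we find by induction that a subword of length $17\cdot4^{n-1}-1\le5\cdot4^n$ determines its position modulo $4^n$. In particular $K$ contains no periodic point.

Let $\Lip(g)\le1$. Replacing by $0$ all letters after the first $4^n$ and taking successive differences, write $g=\text{const}+\sum_{n\ge0}g_n$. Here $g_n$ depends on the first $4^n$ letters, and $|g_n|\le2\cdot2^{-4^{n-1}}$.

Every $(n+1)$-block begins with $\varsigma^n(0)$. So the sum of $g_n(T^j\om)$ over the positions $j$ of an $(n+1)$-block depends only on which of the two words it is. An $(n+2)$-block contains each of them twice. Hence the sum over any $(n+2)$-block is the same number, say $4^{n+2}a_n$. Define
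$$
u_n(T^j\om)=-\sum_{j\le i<j'}\big(g_n(T^i\om)-a_n\big),
$$
where $j'$ is the least multiple of $4^{n+2}$ with $j'\ge j$. This quantity depends only on the first $5\cdot4^{n+2}=320\cdot4^{n-1}$ letters of $T^j\om$. So $u_n$ extends to $K$, where $g_n=u_n\circ T-u_n+a_n$ and $|u_n|\le C\,4^n\,2^{-4^{n-1}}$.

For $\alpha=1/400$, the $\alpha$-H\"older constant of $u_n$ is at most $C\,4^n\,2^{-4^{n-1}/5}$, which is summable. Therefore $g=u\circ T-u+a$ on $K$, where $a$ is a constant and the $\alpha$-H\"older constant of $u=\sum u_n$ is bounded independently of $g$. Extend $u$ to $X$ with the same H\"older constant. Then
$$
|g-(u\circ T-u+a)|\le C_0\,d(\cdot,K)^\alpha ,
$$
with $C_0$ independent of $g$.

Let $F=-(C_0+1)\,d(\cdot,K)^\alpha$. Every invariant probability $\mu$ satisfies
$$
\int(F+g)\,d\mu\le a-\int d(x,K)^\alpha\,d\mu ,
$$
and the left side equals $a$ if $\mu$ is supported on $K$. So the maximizing measures of $F+g$ are exactly the invariant probabilities on $K$. We have seen that all of them give the same integral to each Lipschitz function, so there is only one. It is not periodic. \qed

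\begin{thebibliography}{99}

\bibitem{BZ} J. Bochi and Y. Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, arXiv:1501.00961.

\bibitem{Bou} T. Bousch, \emph{Le poisson n'a pas d'ar\^etes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 489--508.

\bibitem{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity \textbf{20} (2007), 845--853.

\bibitem{Co} G. Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. \textbf{205} (2016), 383--412; arXiv:1307.0559.

\bibitem{CLT} G. Contreras, A. O. Lopes and Ph. Thieullen, \emph{Lyapunov minimizing measures for expanding maps of the circle}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1379--1409.

\bibitem{DLZ} J. Ding, Z. Li and Y. Zhang, \emph{On the prevalence of the periodicity of maximizing measures}, arXiv:2303.00536.

\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

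\bibitem{HKL} Z. Hao, I. Koval and Z. Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

\bibitem{HJXZ} W. Huang, O. Jenkinson, L. Xu and Y. Zhang, \emph{Typical periodic optimization for dynamical systems: symbolic dynamics}, arXiv:2603.07224.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.

\bibitem{HO} B. R. Hunt and E. Ott, \emph{Optimal periodic orbits of chaotic systems occur at low period}, Phys. Rev. E \textbf{54} (1996), 328--337.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{Je} O. Jenkinson, \emph{Ergodic optimization in dynamical systems}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 2593--2618.

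\bibitem{JLS} Y. Jiang, Z. Li and Y. Sun, \emph{Typical periodic optimization and freezing phase transition: Dini potentials and beyond}, arXiv:2610.31327.

\bibitem{Ts} M. Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity \textbf{14} (2001), 1011--1027.

\bibitem{YH} G. Yuan and B. R. Hunt, \emph{Optimal orbits of hyperbolic systems}, Nonlinearity \textbf{12} (1999), 1207--1224.

\end{thebibliography}

\end{document}
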